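\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem*{bthm}{Main Theorem}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\mh}{\mathsf h}
\newcommand{\ms}{\mathsf s}
\newcommand{\mk}{\mathsf k}
\newcommand{\mz}{\mathsf z}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
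\newcommand{\cQ}{\mathcal Q}
\newcommand{\Ro}{\mathring R}
\newcommand{\hn}{\hat\nabla}
\newcommand{\e}{\varepsilon}

\title[Surgery and Einstein metrics in higher rank]{Dehn surgery and Einstein metrics\\ modelled on $\SL_3(\RR)/\SO_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a family of complete Einstein deformations of the rank two
symmetric space $\SL_3(\RR)/\SO_3$, and use it to find Einstein metrics on
infinitely many closed five-manifolds obtained by Dehn surgery on compact
quotients of that space. These manifolds are aspherical and their fundamental
groups have property (T), but they are not homotopy equivalent to locally
symmetric spaces, or to any compact space of nonpositive curvature.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns Einstein metrics which are modelled on a symmetric space of
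noncompact type without being locally symmetric. In rank one there are two
sources of these. Complete examples come from deforming the structure at
infinity, as in the work of Graham and Lee \cite{GL} and Biquard \cite{Biq}.
Closed examples come from modifying a locally symmetric manifold in codimension
two and gluing in a model metric. This was done for Dehn fillings of real
hyperbolic cusps by Anderson \cite{And} and Bamler \cite{BamD}, for the branched
covers of Gromov and Thurston \cite{GT} by Fine and Premoselli \cite{FP} and
Hamenst\"adt and J\"ackel \cite{HJ}, and for branched covers of ball quotients
by Guenancia and Hamenst\"adt \cite{GH}.

Biquard and Mazzeo proposed a deformation theory in arbitrary rank
\cite{BMs,BM}, and carried it out for products of two rank one spaces. For
irreducible spaces of higher rank, most of what is known points towards
rigidity. An Einstein metric uniformly close to the symmetric one is symmetric
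\cite{BamS}; the lattices have no infinite quotients by noncentral subgroups
\cite{Mar}; and a torsion-free group quasi-isometric to the space is a lattice
\cite{KL}. We show that, in spite of this, both the complete and the closed
examples have counterparts for
\[
X=\SL_3(\RR)/\SO_3 .
\]

The space $X$ contains a totally geodesic copy of $\RR H^2\times\RR$, of
codimension two. Translation along the $\RR$ factor commutes with the stabilizer
of this submanifold. We may therefore cut $X$ along a hypersurface bounded by
$\RR H^2\times\RR$ and reglue by such a translation, as in a screw dislocation
of a crystal. Suppose that in a compact quotient of $X$ the submanifold closes
up and the $\RR$ factor becomes a circle $\lambda$. The dislocation then becomes
a Dehn surgery: one removes a tubular neighbourhood, with meridian $\mu$, and
fills in again so as to kill $\mu\lambda^{-1}$. Our result is the

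\begin{bthm}
There are closed Einstein five-manifolds $(M_j,g_j)$, $j\in\mathbb N$, with
$\Ric(g_j)=-6g_j$ and with pairwise nonisomorphic fundamental groups, each
obtained by one such surgery from a compact quotient of $X$, which have the
following properties.
\begin{enumerate}
\item $M_j$ is aspherical and $\pi_1(M_j)$ has Kazhdan's property {\rm(T)}.
\item $\pi_1(M_j)$ has no proper cocompact isometric action on a
$\mathrm{CAT}(0)$ space. In particular, $M_j$ is not homotopy equivalent to a
closed locally symmetric manifold.
\item The metrics $g_j$ have uniformly bounded curvature, injectivity radius
bounded below, and volume tending to infinity. For each $\delta>0$, outside a
set whose volume is bounded independently of $j$, the metric $g_j$ is
$\delta$-close in $\mathcal C^2$ to one locally isometric to $X$.
\end{enumerate}
\end{bthm}

The universal covers are thus contractible complete Einstein manifolds with
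cocompact isometry group which look like $X$ at most points. By (2) and
\cite{KL} they are not even quasi-isometric to $X$. The local models form a
one-parameter family of complete Einstein metrics of cohomogeneity one on
$\RR^5$, see Theorem~\ref{th:model}.

The final gluing follows the scheme of \cite{FP,HJ}, but three new issues arise
before it. The first is arithmetic. The size $\tau$ of the dislocation is
$(2\pi)^{-1}\log u$ for a Salem number $u$, and these numbers are conjectured to
be bounded away from $1$ (see \cite{FrP} for their relation to short geodesics).
An argument valid for `sufficiently small' $\tau$ therefore gives no closed
examples. We must reach Lehmer's number $1.17628\ldots$, for which
$\tau=0.0258\ldots$, and this is why explicit constants appear throughout. The
second issue is that the model metric is not explicit, nor is the curvature
negative. We solve the linearized equation in closed form, and then obtain both
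the model and its nondegeneracy from a maximum principle. The third is that,
in view of (2), asphericity cannot come from the Cartan--Hadamard theorem. We
prove instead that there are no minimal two-spheres, using the invariant cubic
form on $X$.

The construction also shows that a pinching theorem for $X$ with no bound on the
diameter would imply Lehmer's conjecture for Salem numbers
(Corollary~\ref{cor:salem}). We note finally that the symmetry groups of our
models are those which act on the Moulton planes \cite[\S34]{Sal}. This suggests
that $\pi_1(M_j)$ acts on a non-Desarguesian projective plane at infinity, like
the exotic lattices in $\tilde A_2$-buildings \cite{BCL}, but we do not prove
this.

For tensors and matrices, $|\cdot|$ is the Hilbert--Schmidt norm and
$\|\cdot\|$ is the operator norm; $\|\cdot\|_2$ is the $L^2$ norm. Curvature
tensors are measured as endomorphisms of $\Lambda^2$. We write
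$(\Ro k)_{ij}=R_{ipjq}k^{pq}$, with the sign for which $\Ro g=\Ric$.

The dislocations are defined in \S\ref{sec:dis} and the closed manifolds in
\S\ref{sec:sur}. An approximate model is constructed in \S\ref{sec:app} and
corrected to an Einstein metric in \S\ref{sec:mod}. The topological assertions
are proved in \S\ref{sec:top}, and \S\ref{sec:glue} contains the gluing. Some
elementary inequalities are left to the Appendix.

\section{Dislocations of the symmetric space}\label{sec:dis}

\subsection*{The symmetric metric}
Let $G=\mathrm{PGL}_3(\RR)\cong\SL_3(\RR)$, and split its Lie algebra as
$\fk\oplus\fp$ into skew and symmetric matrices. The metric $g_0$ on $X$ is given
by $\frac12\tr(\xi\eta)$ on $\fp$. Its curvature is
$R_0(\xi,\eta)=-\mathrm{ad}[\xi,\eta]$. The curvature operator equals $-5$ on
$\fk\subset\Lambda^2\fp$ and vanishes on the complement, and $\Ric(g_0)=-6g_0$.
Under $\SO_3$, the space $\fp$ has spin $2$, and $\mathrm{Sym}^2\fp$ has
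components of spin $j=0,2,4$. On these
\begin{equation}\label{eq:R0}
\Ro_0=\tfrac12j(j+1)-6=-6,\ -3,\ 4 .
\end{equation}

For $i<j$, let $P_{ij}\in\fp$ and $K_{ij}\in\fk$ be the elementary matrices with
entry $1$ in position $(i,j)$. The group $H=\{\diag(A,1):\det A>0\}\subset G$
has Lie algebra spanned by
\[
\mh=\diag(1,-1,0),\quad \ms=P_{12},\quad \mk=K_{12},\quad \mz=\tfrac13\diag(-1,-1,2).
\]
The dual left-invariant forms satisfy
\[
d\sigma_\mh=2\sigma_\ms\wedge\sigma_\mk,\quad
d\sigma_\ms=-2\sigma_\mh\wedge\sigma_\mk,\quad
d\sigma_\mk=2\sigma_\ms\wedge\sigma_\mh,\quad d\sigma_\mz=0 .
\]
The $H$-orbit of the base point $o$ is a totally geodesic $\RR H^2\times\RR$,
which we call the core. The map $(l,r)\mapsto l\exp(rP_{13})o$ identifies
$H\times(0,\infty)$ with its complement. We use the following functions of $r$
throughout:
\begin{gather*}
C=\cosh2r,\quad S=\sinh2r,\quad T=\tanh2r,\quad t=\tanh r,\quad D=3C^2+1,\\
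a=2C/\sqrt D,\quad b=\cosh r,\quad c=\sinh r,\quad \phi=\sqrt{D/12},\quad p=-3S^2/D .
\end{gather*}
Given two more functions $q(r)$, $n(r)$, let $g(q,n)$ be the metric with
orthonormal coframe
\begin{equation}\label{eq:coframe}
\begin{gathered}
e^r=dr,\qquad e^\ms=b(\sigma_\ms-\tfrac12n\,dr),\\
e^\mz=\phi(\sigma_\mz+p\sigma_\mh+q\sigma_\mk),\qquad e^\mh=a\sigma_\mh,\qquad e^\mk=c\sigma_\mk .
\end{gathered}
\end{equation}
Its volume element is a constant multiple of $CS\,dr$ times Haar measure. We
also use the rotated pair
\[
e^1=(e^\mh-\sqrt3\,Ce^\mz)/\sqrt D,\qquad e^2=(e^\mz+\sqrt3\,Ce^\mh)/\sqrt D .
\]
Let $\omega_0$ be the Maurer--Cartan form of $G$, pulled back by
$l\exp(rP_{13})$. In the coframe with $q=n=0$, its $\fp$ component is
\[
e^rP_{13}+e^\ms P_{12}-e^\mk P_{23}+e^1\diag(1,0,-1)+\tfrac1{\sqrt3}e^2\diag(1,-2,1).
\]
Thus $g(0,0)=g_0$. Its $\fk$ component, which is the Levi-Civita connection, is
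\begin{equation}\label{eq:conn0}
t^{-1}e^\mk K_{12}+t\,e^\ms K_{23}+T\,e^1K_{13}.
\end{equation}

\subsection*{The dislocated spaces}
Let $\tilde H=\widetilde{\SL}_2(\RR)\times\RR$ be the universal cover of $H$.

\begin{defi}
For $\tau\in\RR$, let $K_\tau\subset\tilde H$ be the group of elements
$\exp\theta(\mk-\tau\mz)$, acting on $\CC$ by $e^{i\theta}$, and set
$X_\tau=\tilde H\times_{K_\tau}\CC$.
\end{defi}

Thus $X_0=X$. Put $\mu_\tau=\exp2\pi(\mk-\tau\mz)$ and $\mu=\mu_0$; these are
central elements. The complement of the core $\{r=0\}$ in $X_\tau$ is
$\tilde H/\langle\mu_\tau\rangle\times(0,\infty)$. All the metrics $g(q,n)$,
including $g_0$, are defined there.

\begin{lemm}\label{le:smooth}
If $q$ and $n/r^3$ are smooth even functions and $q(0)=\tau$, then $g(q,n)$
extends to a smooth complete $\tilde H$-invariant metric on $X_\tau\cong\RR^5$.
\end{lemm}
\begin{proof}
Write elements of $\tilde H$ as $l_0\exp(\zeta\mz)\exp\theta(\mk-\tau\mz)$, with
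$l_0$ in the connected upper triangular subgroup of $\widetilde{\SL}_2(\RR)$.
Then $(l_0,\zeta,re^{i\theta})$ are global coordinates on $X_\tau$, and we use
them to identify $X_\tau$ with $X$. The forms $\sigma_\mh,\sigma_\ms,\sigma_\mk$
are independent of $\tau$, the form $\sigma_\mk-d\theta$ is smooth, and
$\sigma_\mz=d\zeta-\tau\,d\theta$. Hence
\begin{equation}\label{eq:pot}
\sigma_\mz+q\sigma_\mk=d\zeta+\vartheta,\qquad \vartheta=q\sigma_\mk-\tau\,d\theta,
\end{equation}
and $\vartheta$ is smooth across the core. The metric $g(q,n)$ is the pullback
of $g_0$ by the unipotent endomorphism
$1+\mz\otimes\vartheta-\frac12n\,\ms\otimes dr$ of $TX$, where $\mz,\ms$ are
regarded as left-invariant vector fields. This endomorphism is smooth, since
$r^2\ms$ and $r\,dr$ are. Completeness holds because $|dr|=1$ and the level sets
of $r$ are homogeneous.
\end{proof}

\section{Surgery on arithmetic quotients}\label{sec:sur}

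A Salem number is an algebraic integer $u_*>1$ of degree at least four,
conjugate to $u_*^{-1}$, whose other conjugates have modulus one. Lehmer's
number, the largest real root of $x^{10}+x^9-x^7-x^6-x^5-x^4-x^3+x+1$, is a Salem
number with $\log u_*<0.1624<2\pi\cdot0.026$.

\begin{prop}\label{pr:arith}
Let $u_*$ be a Salem number. There exist $u\in(1,u_*]$, a uniform lattice
$\Lambda\subset H$ containing $\lambda=\diag(1,1,u)$, and finite index subgroups
$\Gamma_j\supset\Lambda$ of a torsion-free uniform lattice $\Gamma\subset G$,
such that:
\begin{enumerate}
\item the tube $\{r\le j\}\subset\Lambda\backslash X$ embeds in $\Gamma_j\backslash X$;
\item $\dim H^1(\Gamma_j;\FF_2)\ge j$;
\item if $\tau=(2\pi)^{-1}\log u$ and $\tilde\Lambda\subset\tilde H$ is the
preimage of $\Lambda$, then $\mu_\tau\in\tilde\Lambda$, and
$\tilde\Lambda/\langle\mu_\tau\rangle$ acts freely and properly on $X_\tau$.
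\end{enumerate}
\end{prop}
\begin{proof}
Let $\cO$ be the ring of integers of $\mathbb Q(u_*)\subset\RR$, with the
involution $\bar u_*=u_*^{-1}$. The solutions of $v\bar v=1$ in $\cO$ have
modulus one at all complex places, so they form a discrete group $\pm u^\ZZ$,
with $1<u\le u_*$. Let $\Gamma_0$ be the image in $G$ of
\[
\mathrm U_3(\cO)=\{\gamma\in \mathrm{GL}_3(\cO):{}^t\bar\gamma\gamma=1\}.
\]
The group $\mathrm{SU}_3$ over $\mathbb Q(u_*+u_*^{-1})$ is $\SL_3(\RR)$ at one
real place and compact at the others. Hence $\Gamma_0$ is a uniform lattice
\cite[Ch.~4]{PR}, and it contains $\lambda$.

There are finitely many conjugacy classes of torsion elements in $\Gamma_0$. Let
$N$ be an even common multiple of their orders. By recurrence on a torus, there
are arbitrarily large $m\equiv1\pmod N$ for which $u^m$ is close to $u$ at every
complex place, and then the ideal $I=(u^m-1)$ has large norm. Choose $m$ so that
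$2\notin I$ and no nontrivial torsion element is scalar modulo $I$. Let $\Gamma$
be the group of elements of $\Gamma_0$ which are congruent modulo $I$, up to a
scalar, to a power of $\lambda$. Since $\lambda^m\equiv1$ and $m$ is prime to
$N$, this group is torsion-free.

Let $\Lambda$ be the centralizer of $\lambda$ in $\Gamma$. As for any element of
a uniform lattice, it is cocompact in the centralizer of $\lambda$ in $G$. Its
elements have the form $\diag(A,1)$ with $A\in\mathrm U_2(\cO)$, so
$\det A\in\pm u^\ZZ$. The sign is positive, because $(\det A)^m\equiv1$ modulo
$I$ and $m$ is odd. Thus $\Lambda\subset H$.

Put $\tilde\lambda=\exp(2\pi\tau\mz)$. This is a lift of $\lambda$, and
$\mu_\tau=\mu\tilde\lambda^{-1}$. If a conjugate of $\exp\theta(\mk-\tau\mz)$
with $0<\theta<2\pi$ lay in $\tilde\Lambda$, its image would have
$\det A=u^{\theta/\pi}$. Then $\theta=\pi$ and $A=-\sqrt u\cdot\mathrm{Id}$,
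contrary to the choice of $u$. As $K_\tau/\langle\mu_\tau\rangle$ is compact,
this proves (3).

Only finitely many double cosets $\Lambda\gamma\Lambda$ in $\Gamma$ move the core
to within distance $2j$ of itself. A centralizer in a residually finite group is
an intersection of subgroups of finite index. So some finite index subgroup
$\Gamma_j'\supset\Lambda$ misses all these double cosets other than $\Lambda$.
This gives (1) for every group between $\Lambda$ and $\Gamma'_j$.

Finally, choose primes $\mathfrak p_1,\dots,\mathfrak p_j$ of $\cO$ over distinct
large rational primes $p_i$ which split completely. By strong approximation
\cite[Ch.~7]{PR}, the image of $\Gamma'_j$ in $\prod\mathrm{PGL}_3(\FF_{p_i})$
contains $\prod\mathrm{PSL}_3(\FF_{p_i})$. Let $\Gamma_j\subset\Gamma_j'$ consist
of the elements which have the form $\diag(A_i,1)$ modulo each $\mathfrak p_i$.
The Legendre symbols of the $\det A_i$ map $\Gamma_j$ onto $(\ZZ/2)^j$.
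\end{proof}

Set $Y_\tau=\tilde\Lambda\backslash X_\tau$. The complement of its core is
$\Lambda\backslash H\times(0,\infty)$, exactly as for $\Lambda\backslash X$.

\begin{defi}
The closed manifold $M_j$ is obtained from $\Gamma_j\backslash X$ by replacing
the tube $\{r\le j\}\subset\Lambda\backslash X$ with the tube
$\{r\le j\}\subset Y_\tau$.
\end{defi}

By van Kampen's theorem, $\Gamma_j$ and $\pi_1(M_j)$ are the quotients of the
fundamental group of the complement of the core by the relations $\mu=1$ and
$\mu=\tilde\lambda$, respectively. Therefore
\begin{equation}\label{eq:quot}
\pi_1(M_j)/\langle\!\langle\mu\rangle\!\rangle\cong\Gamma_j/\langle\!\langle\lambda\rangle\!\rangle .
\end{equation}
From now on we assume that
\[
0<\tau\le0.026 .
\]

\section{The approximate Einstein metric}\label{sec:app}

\subsection*{Curvature calculations}
Let $V$ be the span of $e_\mz,e_\mh,e_\mk$, in this order. The structure
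equations of \eqref{eq:coframe} are
\[
de^i=U^i_j\,e^r\wedge e^j+A^i_j\,e^\ms\wedge e^j\quad(i,j=\mz,\mh,\mk),\qquad
de^\ms=t\,e^r\wedge e^\ms+2\langle J\cdot,\cdot\rangle .
\]
Here $J$ is the skew endomorphism of $V$ with $Je_\mz=0$ and
$Je_\mk=(b/ac)\,e_\mh$, and
\[
U=\begin{pmatrix}\phi'/\phi&u_1+\upsilon&u_2\\0&a'/a&\nu_1\\0&\nu_2&c'/c\end{pmatrix},\qquad
A=\begin{pmatrix}0&w_2&2\phi p/bc\\0&0&2a/bc\\0&2c/ab&0\end{pmatrix},
\]
where
\begin{gather*}
u_1=\frac{\phi p'}a=-\frac{4\sqrt3\,S}D,\qquad \upsilon=\frac{\phi nq}a,\qquad
u_2=\frac{\phi(q'+np)}c,\\
\nu_1=\frac{na}c,\qquad\nu_2=\frac{nc}a,\qquad w_2=\frac{2\phi q}{ab}.
\end{gather*}
Put $\nu=\nu_1+\nu_2$. Denote symmetric and skew parts by subscripts $\pm$, and
set $L=U_+$, $B=A_++J$ and $\Omega=J-A_-$. By Koszul's formula, for
$\xi,\eta\in V$ with constant coefficients,
\begin{equation}\label{eq:conn}
\begin{gathered}
\nabla_\xi e_r=L\xi,\qquad\nabla_\xi e_\ms=B\xi,\qquad
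\nabla_\xi\eta=-\langle L\xi,\eta\rangle e_r-\langle B\xi,\eta\rangle e_\ms,\\
\nabla_{e_r}\xi=-U_-\xi,\qquad\nabla_{e_\ms}\xi=\Omega\xi,\qquad
\nabla_{e_\ms}e_r=te_\ms,\qquad \nabla_{e_r}e_r=0 .
\end{gathered}
\end{equation}
The plane $e_r\wedge e_\ms$ has curvature $-1$, and components of $R$ with an odd
number of arguments in $V$ vanish. By the Bianchi identity, the rest of $R$ is
determined by its restriction $\cR_V$ to $\Lambda^2V$ and by three endomorphisms
of $V$:
\begin{equation}\label{eq:curv}
\begin{aligned}
\langle \cR_V(\xi\wedge\eta),\xi'\wedge\eta'\rangle
&=-\langle L\xi\wedge L\eta+B\xi\wedge B\eta,\xi'\wedge\eta'\rangle\\
&\qquad+2\langle J\xi,\eta\rangle\langle\Omega\eta',\xi'\rangle,\\
\cR_{\ms\ms}:=R(\cdot,e_\ms)e_\ms&=-(tL+\Omega B+BA),\\
\cR_{\ms r}:=R(\cdot,e_\ms)e_r&=tB-\Omega L-LA,\\
\cR_{rr}:=R(\cdot,e_r)e_r&=-(L'-[U_-,L]+L^2).
\end{aligned}
\end{equation}
Taking traces gives
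\begin{equation}\label{eq:ric}
\begin{gathered}
2\Ric|_V=-\frac{2(CSL)'}{CS}+[U,U^*]+[A,A^*]+2(A^*J-JA)+4J^2,\\
\Ric_{rr}=-1-\tr L'-\tr L^2,\qquad\Ric_{\ms\ms}=-1-t\tr L-\tr B^2,\\
\Ric_{r\ms}=-\tr(LA).
\end{gathered}
\end{equation}

\subsection*{The linearized solution}
Terms linear in $(q,n)$ occur only in $\Ric_{\mz\mk}$, $\Ric_{r\ms}$ and
$\Ric_{\mh\mk}$. With $\Pi=CS\phi u_2/c$, the first two linear terms vanish
exactly when
\[
\Pi'=-S^2n+\frac{4CS\phi^2}{a^2b^2}\,q,\qquad
CS\Big(\frac ac+\frac ca\Big)^2n-S^2q+p\Pi=0 .
\]
The third then vanishes too. Indeed, given the first equation, the derivative of
the left side of the second is $-2CS(a/c+c/a)$ times the linear part of
$\Ric_{\mh\mk}$. In terms of $w=Dq+3\Pi$, these equations and the definition of
$\Pi$ become
\begin{gather*}
n=\frac{8CS(C-1)}{(3C-1)^2(C+1)^4}\,w,\qquad
\frac{dw}{dC}=\frac w{C(C+1)}+\frac{3(3C-1)(C+1)^2}{4C}\,q,\\
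\frac{dq}{dC}=-\frac q{C(C+1)}+\frac{7C^2-4C+1}{C(3C-1)^2(C+1)^3}\,w .
\end{gather*}
Substitution shows that a solution is
\begin{equation}\label{eq:sol}
q=\frac{4\tau(5C-1)}{\sqrt C\,(3C-1)(C+1)^3},\qquad
w=-\frac{2\tau(15C-1)}{\sqrt C\,(C+1)} .
\end{equation}
Let $\bar g=g(q,n)$ for this solution. It is smooth on $X_\tau$ by
Lemma~\ref{le:smooth}, and $\bar g-g_0=O(e^{-6r})$ with all derivatives. Write
$\upsilon^\sharp=(SD\upsilon)'/(SD)$. The next lemma is proved in the Appendix.

\begin{lemm}\label{le:elem}
We have $|u_1|\le1$, $|\upsilon|\le1.09\,\tau^2t$, and
\begin{gather*}
u_2^2+\nu^2\le27.5\,\tau^2C^{-4},\qquad w_2^2\le1.5\,\tau^2C^{-4},\\
|\upsilon|\le0.81\,\tau^2C^{-4},\qquad|\upsilon^\sharp|\le4\,\tau^2C^{-4}.
\end{gather*}
\end{lemm}

\subsection*{Estimates}
Away from the core, the frame of $\bar g$ identifies each tangent space with
$\fp$. This gives a meaning to $R_0$, and to the component $h_4$ of spin $4$ of
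a symmetric tensor $h$.

\begin{prop}\label{pr:app}
The metric $\bar g$ has the following properties.
\begin{enumerate}
\item $E=\Ric(\bar g)+6\bar g$ satisfies $|E|\le0.018\,C^{-4}$.
\item $|R-R_0|\le0.3\,(\tau/0.026)$, and $-6.38\le\Ro\le4.38$.
\item For every $\tilde H$-invariant symmetric tensor $h$,
\[
|\nabla h|^2\ge|\nabla_{e_r}h|^2+9.9\,T^2|h_4|^2-0.37\,|h|^2 .
\]
\end{enumerate}
\end{prop}
\begin{proof}
(1) The terms of order zero and one in $\tau$ vanish. Put
$\rho=2u_1\upsilon+\upsilon^2$, so that $|\rho|\le1.7\tau^2C^{-4}$. What remains
of \eqref{eq:ric} is
\begin{gather*}
2E|_V=\begin{pmatrix}
u_2^2+w_2^2+\rho&u_2\nu_1-\upsilon^\sharp&\upsilon\nu_2\\
u_2\nu_1-\upsilon^\sharp&\nu_1^2-\nu_2^2-w_2^2-\rho&-\upsilon u_2\\
\upsilon\nu_2&-\upsilon u_2&\nu_2^2-\nu_1^2-u_2^2\end{pmatrix},\\
2E_{rr}=-u_2^2-\nu^2-\rho,\qquad2E_{\ms\ms}=-w_2^2,\qquad2E_{r\ms}=-\upsilon w_2 .
\end{gather*}
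Note that $\nu_1$ and $\nu_2$ have the same sign. In units of $\tau^2C^{-4}$,
the upper left $2\times2$ block has norm at most
$27.5+(2\cdot3.2^2+2\cdot4^2)^{1/2}<34.75$. The other diagonal entries are at
most $27.5$, $29.2$ and $1.5$, and the cubic entries have total norm less than
$1$. Hence $|2E|\le53.1\,\tau^2C^{-4}\le0.036\,C^{-4}$.

(2) Let a dot denote the difference between a quantity for $\bar g$ and for
$g_0$; for the rest of this proof, undotted matrices refer to $g_0$. Write
$\xi\otimes\eta$ for the map $\langle\eta,\cdot\rangle\xi$, and
$\xi\vee\eta=\xi\otimes\eta+\eta\otimes\xi$. Then $\dot J=0$ and
\[
\dot L=\ell\vee e_\mk+\tfrac12\upsilon\,e_\mz\vee e_\mh,\qquad
\ell=\tfrac12(u_2e_\mz+\nu e_\mh),\qquad\dot A=w_2\,e_\mz\otimes e_\mh .
\]
With $m_\pm=e_1\pm\sqrt3e_2$, formula \eqref{eq:conn0} gives
\begin{gather*}
L=2T\,e_1\otimes e_1+t^{-1}e_\mk\otimes e_\mk,\qquad
B=T\,e_\mk\otimes e_1+t^{-1}m_+\otimes e_\mk,\\
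\Omega=t(e_\mk\otimes m_--m_-\otimes e_\mk),\qquad A=B-\Omega .
\end{gather*}
In particular $A^*e_\mk=Te_1-tm_-=(2t/a)e_\mh$, which has norm at most $2t$. By
Lemma~\ref{le:elem}, $|\ell|\le0.0682\,C^{-2}$ and $0\le w_2\le0.0319\,C^{-2}$.
Since $tC^{-2}\le0.215$ and $TC^{-2}\le0.385$,
\[
t|\ell|\le0.015,\quad T|\ell|\le0.027,\quad tw_2\le0.007,\quad Tw_2\le0.0125 .
\]

Consider first the part of $\dot R$ which is linear in $\tau$. By
\eqref{eq:curv}, the only nonzero entries of $\dot\cR_{\ms\ms}$ and $\dot\cR_V$
are the following and their transposes:
\begin{align*}
\dot\cR_{\ms\ms}e_\mk&=-(t\ell+t\dot A_+m_-+T\dot A^*e_1),\\
\dot\cR_V(e_1\wedge e_2)&=-2T\langle\ell,e_2\rangle\,e_1\wedge e_\mk-T\,e_\mk\wedge\dot A_+e_2 .
\end{align*}
These have norm at most $0.035$ and $0.061$. As the linearized Ricci tensor
vanishes, $\dot\cR_{rr}$ has the same form as $\dot\cR_{\ms\ms}$, with
$|\dot\cR_{rr}e_\mk|\le0.096$. The map $\dot\cR_{\ms r}$ is trace-free, for the
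same reason, and it preserves $\RR e_\mk$ and the plane of $e_1,e_2$. On this
plane it equals
\[
t\dot A_++Tw_2\begin{pmatrix}\sin2\gamma&2\cos^2\gamma\\1&0\end{pmatrix}
+t\,m_-\otimes\ell-\ell\otimes A^*e_\mk,\qquad\sin\gamma=D^{-1/2}.
\]
This block has norm at most $tw_2/\sqrt2+\sqrt5\,Tw_2+4t|\ell|\le0.093$. Its
trace is at most $Tw_2+4t|\ell|\le0.073$ in modulus, and its off-diagonal entries
differ by at most $Tw_2+T|\ell|\le0.04$. Now
\begin{equation}\label{eq:norm}
|\dot R|^2=|\dot\cR_V|^2+|\dot\cR_{\ms\ms}|^2+|\dot\cR_{rr}|^2
+2|\dot\cR_{\ms r}|^2+|\dot\cR_{\ms r}-\dot\cR_{\ms r}^*|^2 ,
\end{equation}
so the squared norm of the linear part is at most
\[
2(0.035^2+0.061^2+0.096^2+0.093^2+0.073^2+0.04^2)<0.25^2 .
\]

For the terms of higher order we use $|L|\le\sqrt5/t$ and
$|A|,|\Omega|\le\sqrt8/t$, together with $|\upsilon|/t\le0.00074$. By
\eqref{eq:curv}, their contributions to $\cR_V$, $\cR_{\ms r}$ and
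$\cR_{\ms\ms}$ are bounded respectively by
\[
|\Lambda^2\dot L|+\tfrac14w_2^2+\sqrt{10}\,|\upsilon|/t,\qquad
2w_2\|\dot L\|+\sqrt8\,|\upsilon|/t,\qquad w_2^2+|\upsilon| .
\]
Here $\|\dot L\|\le0.069$ and $|\Lambda^2\dot L|\le0.005$, so each of these is
less than $0.008$. By (1), the contribution to $\cR_{rr}$ is then at most
$0.018+3\cdot0.008=0.042$. By \eqref{eq:norm} the higher order part has norm less
than $0.05$. Thus $|\dot R|\le0.3$, and all the bounds used decrease at least
linearly with $\tau$. Finally, in a frame which diagonalizes $k$,
\[
|\langle(\Ro-\Ro_0)k,k\rangle|=\Big|2\sum_{i<j}\dot R_{ijij}k_ik_j\Big|
\le2\sqrt{2/5}\,|\dot R|\,|k|^2\le0.38\,|k|^2 .
\]
We conclude by \eqref{eq:R0}, and by continuity at the core.

(3) We claim that on the representation of spin $4$,
\begin{equation}\label{eq:eleven}
t^{-2}|K_{12}h|^2+t^2|K_{23}h|^2+T^2|K_{13}h|^2\ge11\,T^2|h|^2 .
\end{equation}
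Let $|h|=1$ and $x=t^2$. Since $\sum|K_{ij}h|^2=20$, the left side divided by
$T^2$ is
\[
m+\tfrac14(20-m)(1+x)^2,\qquad\text{where}\quad
m=|K_{13}h|^2+\frac{(1+x)^3}{x^2(3+x)}|K_{12}h|^2 .
\]
This increases with $m$. As $|K_{23}h|^2\le16$, we have $m\ge4$, which suffices
when $x\ge1/3$. When $x\le1/3$ it is enough to show that $m\ge8$, and the
coefficient of $|K_{12}h|^2$ is at least $6.4$. The form $m$ splits according to
the parity of the weights of $K_{12}$. On odd weights, $m\ge4+5.4$. On the
weight vectors $0,\pm2,\pm4$, the operator $-K_{13}^2$ has diagonal entries
$10,8,2$. Its other nonzero entries have modulus $\sqrt{45/2}$ between $0$ and
$\pm2$, and $\sqrt7$ between $\pm2$ and $\pm4$. If $y_i$ is the norm of the part
of $h$ of weight $\pm i$, then
\[
m-8\ge2y_0^2+25.6\,y_2^2+96.4\,y_4^2-2\sqrt{45}\,y_0y_2-2\sqrt7\,y_2y_4\ge0 .
\]
This proves \eqref{eq:eleven}.

The components of an invariant tensor depend only on $r$, so its derivatives
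along the orbits are given by the connection coefficients alone. For the
coefficients \eqref{eq:conn0}, their squared norm is at least $11T^2|h_4|^2$ by
\eqref{eq:eleven}. By \eqref{eq:conn}, passing to $\bar g$ changes these
derivatives by a term of squared norm at most
\[
4\big(|\dot L|^2+|\dot A_+|^2+\|\dot A_-\|^2\big)|h|^2\le0.041\,|h|^2 .
\]
Now use the inequality $|\xi+\eta|^2\ge0.9|\xi|^2-9|\eta|^2$.
\end{proof}

\section{The model Einstein metric}\label{sec:mod}

\subsection*{The gauged equation}
For the moment let $\bar g$ be any metric on a five-manifold, and put
$E=\Ric(\bar g)+6\bar g$. Norms, derivatives and curvature refer to $\bar g$,
and symmetric tensors are regarded as endomorphisms. For $g=\bar g+h$, let
$W^k=g^{ab}(\Gamma^k_{ab}-\bar\Gamma^k_{ab})$ be the DeTurck vector field, and
write $g^{-1}=1-\tilde h$. By Shi's formula \cite[Lemma~2.1]{Shi}, the tensor
$-2\Ric(g)-12g+\mathcal L_Wg$ equals $\Phi_1(h)$, where
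\begin{equation}\label{eq:Phi}
\Phi_s(h)=\Box h+\{g,\Ro\tilde h-sE\}+Q(\nabla h,\nabla h),\qquad\Box=g^{ab}\nabla_a\nabla_b .
\end{equation}
Here $\{\,,\}$ is the anticommutator and
\begin{multline*}
Q_{ij}=\tfrac12g^{ab}g^{pq}\big(\nabla_ih_{pa}\nabla_jh_{qb}+2\nabla_ah_{jp}\nabla_qh_{ib}
-2\nabla_ah_{jp}\nabla_bh_{iq}\\
-2\nabla_jh_{pa}\nabla_bh_{iq}-2\nabla_ih_{pa}\nabla_bh_{jq}\big).
\end{multline*}
If $\Phi_1(h)=0$, the Bianchi identity for $g$ gives $\Delta W+\Ric(W)=0$, with
$\Delta=\tr\nabla^2$. Hence, with respect to $g$,
\[
(\Delta+W)|W|^2=2|\nabla W|^2+12|W|^2 .
\]
So if the manifold is closed, or if $W\to0$ at infinity, then $W=0$ and $g$ is
Einstein; cf.\ \cite{FLW}.

Fix $\e=1/180$. Let $N$ be a compact five-manifold, possibly with boundary, and
let $s\in[0,1]$. We call $(\bar g,h)$ \emph{admissible} if $h=0$ on $\partial N$
and
\[
|E|\le0.019,\qquad-6.4\le\Ro\le4.38,\qquad|h|\le\e,\qquad|\Phi_s(h)|\le0.001 .
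\]
The first estimate below is an explicit form of one used in \cite{SSS}.

\begin{lemm}\label{le:sub}
If $(\bar g,h)$ is admissible, then
\begin{equation}\label{eq:sub}
\tfrac12\Box|h|^2\ge0.98|\nabla h|^2-2\langle\Ro h,h\rangle-0.001|h|^2
-\big(2.02|E|+|\Phi_s(h)|\big)|h| .
\end{equation}
For any Lipschitz function $\chi$, the number $y=\e^{-1}\|\chi\nabla h\|_2$
satisfies
\begin{equation}\label{eq:cacc}
y\|d\chi\|_2\le2.1\|d\chi\|_2^2+8\|\chi\|_2^2,\qquad
y^2\le4.31\|d\chi\|_2^2+33\|\chi\|_2^2 .
\end{equation}
\end{lemm}
\begin{proof}
Work in a $g$-orthonormal frame. Write $\nabla_ih_{ap}=\Sigma_{iap}+\Sigma'_{iap}$,
where $\Sigma$ is the totally symmetric part, and put
$\Sigma''_{iap}=\frac12(\nabla_ah_{ip}-\nabla_ph_{ia})$. Then
$|\Sigma''|^2=\frac34|\Sigma'|^2$ and
\[
Q_{ij}=\tfrac32\langle\Sigma'_i,\Sigma'_j\rangle
-\big(\tfrac32\langle\Sigma_i,\Sigma_j\rangle+2\langle\Sigma''_i,\Sigma''_j\rangle\big).
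\]
This is a difference of two nonnegative matrices, each of trace at most
$\frac32|\nabla h|_g^2$. Hence $|Q|_g\le\frac3{\sqrt2}|\nabla h|_g^2$, and so
$|Q|\le2.2|\nabla h|^2$. The gradient terms in $\frac12\Box|h|^2$ are therefore
at least $(1-3.2\e)|\nabla h|^2$. Next, $\tilde h=h-h^2+h^2\tilde h$, so the
cubic terms cancel in
$\langle\{g,\Ro\tilde h\},h\rangle=2\langle\Ro\tilde h,h+h^2\rangle$. This
differs from $2\langle\Ro h,h\rangle$ by at most $26\e^2|h|^2$, and
\eqref{eq:sub} follows.

In particular $\frac12\Box|h|^2\ge0.98|\nabla h|^2-16\e^2$. Multiply by $\chi^2$
and integrate by parts. For symmetric tensors in dimension five,
$|\dv k|\le\sqrt3|\nabla k|$, so $|\nabla_ag^{ab}|\le1.76|\nabla h|$. We obtain
\[
0.97y^2\le2.012\,y\|d\chi\|_2+16\|\chi\|_2^2,
\]
which implies both parts of \eqref{eq:cacc}.
\end{proof}

Because of \eqref{eq:cacc}, a $\mathcal C^0$ bound for $h$ is enough to control
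the linearized operator.

\begin{prop}\label{pr:coer}
Let $(\bar g,h)$ be admissible, and let $\mathcal P$ be the linearization of
$-\Phi_s$ at $h$. For all $k$ vanishing on $\partial N$,
\[
\int\langle\mathcal Pk,k\rangle\ge0.008\|\nabla k\|_2^2+0.04\|k\|_2^2 .
\]
\end{prop}
\begin{proof}
With $\hat k=g^{-1}kg^{-1}$, we have
\[
-\mathcal Pk=\Box k-\hat k^{ab}\nabla_a\nabla_bh+2Q(\nabla h,\nabla k)+Q'
+\{k,\Ro\tilde h-sE\}+\{g,\Ro\hat k\}.
\]
Here $Q'$ comes from varying the factors $g^{-1}$ in $Q$, and
$|Q'|\le9.16|k||\nabla h|^2$. Put $K_0=\|k\|_2$, $K_1=\|\nabla k\|_2$ and
$Y=\|\,|k|\nabla h\|_2$. After integration by parts,
\begin{align*}
-\textstyle\int\langle\Box k,k\rangle&\ge(1-\e)K_1^2-1.76\,YK_1,\\
\big|\textstyle\int\hat k^{ab}\langle\nabla_a\nabla_bh,k\rangle\big|
&\le1.02\,YK_1+Y\|\dv\hat k\|_2,
\end{align*}
and $\|\dv\hat k\|_2\le\|\dv k\|_2+0.02K_1+3.53Y$. The terms $2Q$ and $Q'$
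contribute at most $4.4\,YK_1+9.16\,Y^2$. We also have
$|\langle\{k,\Ro\tilde h-sE\},k\rangle|\le0.11|k|^2$. Finally,
$|\hat k-k+\{h,k\}|\le3.1\e^2|k|$, so
\[
\langle\{g,\Ro\hat k\},k\rangle=\langle\Ro\hat k,2k+\{h,k\}\rangle
\le2\langle\Ro k,k\rangle+0.074|k|^2 .
\]
Using $Y\|\dv k\|_2\le0.9\|\dv k\|_2^2+0.28Y^2$, we arrive at
\begin{multline*}
\int\langle\mathcal Pk,k\rangle\ge(1-\e)K_1^2-0.9\|\dv k\|_2^2-2\int\langle\Ro k,k\rangle\\
-0.184K_0^2-7.2\,YK_1-13\,Y^2 .
\end{multline*}
The derivation of \eqref{eq:cacc} applies to $\chi=|k|$ with $K_1$ in place of
$\|d\chi\|_2$, by Kato's inequality. It gives
$7.2\,YK_1+13\,Y^2\le0.086K_1^2+0.334K_0^2$. On the other hand, Koiso's
Weitzenb\"ock formula \cite{Koi} for $\|d^\nabla k\|_2^2$ gives
\[
K_1^2-\|\dv k\|_2^2\ge\int\langle\Ro k-\Ric\circ k,k\rangle
\ge\int\langle\Ro k,k\rangle+5.98K_0^2 .
\]
Hence
\[
\int\langle\mathcal Pk,k\rangle\ge0.008K_1^2+(0.9\cdot5.98-1.1\cdot4.38-0.52)K_0^2,
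\]
and the last coefficient is $0.044$.
\end{proof}

\subsection*{Existence}
We now return to the metric $\bar g$ of \S\ref{sec:app}.

\begin{theo}\label{th:model}
For $0<\tau\le0.026$ there is a complete $\tilde H$-invariant metric
$g_\tau=\bar g+h$ on $X_\tau\cong\RR^5$ with $\Ric(g_\tau)=-6g_\tau$. It
satisfies $|h|\le\e C^{-2}$, and $g_\tau-g_0=O(e^{-4r})$ with all derivatives.
\end{theo}
\begin{proof}
Pass to a quotient manifold of $X_\tau$ with compact core. For instance, divide
by $\exp(2\pi\tau\mz)$ and the preimage of a torsion-free uniform lattice of
$\SL_2(\RR)$. On the tube $N_\varrho=\{r\le\varrho\}$, $\varrho\ge1$, we solve
\begin{equation}\label{eq:dir}
\Phi_s(h)=0,\qquad h|_{\partial N_\varrho}=0,\qquad|h|\le\e,
\end{equation}
for invariant $h$ by continuity in $s$, starting from $h=0$ at $s=0$. Any
solution is admissible, by Proposition~\ref{pr:app}.

We first improve the bound on $|h|$. The function $f=C^{-2}=1-T^2$ satisfies
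$f'=-4Tf$ and $\Delta f=(16T^2-16)f$. Also, with $L$ the matrix for $\bar g$,
\[
|\nabla^2f|^2=\big((24T^2-8)^2+16T^2(|L|^2+t^2)\big)f^2\le(19f)^2 .
\]
Hence $\Box f\le(16T^2-15.89)f$. At a positive maximum of $|h|/f$ we therefore
have
\[
\tfrac12\Box|h|^2\le\big(\Box f/f+16T^2g^{rr}\big)|h|^2\le(32.09\,T^2-15.89)|h|^2 .
\]
At this point $|\nabla_{e_r}h|^2\ge16T^2|h|^2$. Now apply \eqref{eq:sub} and
Proposition~\ref{pr:app}. On the components of spin $0$ and $2$ we have
$-2\Ro_0\ge6$, and on spin $4$ we have $-2\Ro_0=-8$. This gives
\[
\tfrac12\Box|h|^2\ge\big(0.98(25.9\,T^2-0.37)-8.761\big)|h|^2-2.02|E||h| .
\]
At the core $T=0$, and this holds simply because $|\nabla h|^2\ge0$. Comparing
the two inequalities, $6.71(1-T^2)|h|\le2.02\cdot0.018\,C^{-4}$ at the maximum
point. Therefore
\begin{equation}\label{eq:C0}
|h|\le0.00542\,C^{-2}<\e C^{-2}
\end{equation}
everywhere.

Next, $|\nabla h|$ is bounded independently of $s$ and $\varrho$. Suppose instead
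that $m_i=\max|\nabla h_i|\to\infty$, the maximum being attained at $r=r_i$.
Rescale the metrics by $m_i^2$. Then \eqref{eq:dir} becomes a uniformly elliptic
diagonal system with Lipschitz coefficients and bounded right side, so the
interior and boundary $L^p$ estimates give a $\mathcal C^{1,\alpha}$ bound. It
follows that $|\nabla h_i|\ge m_i/2$ for $r$ in an interval $I_i\ni r_i$ of
length comparable to $1/m_i$. Apply the second inequality in \eqref{eq:cacc} to
a function $\chi(r)$ equal to $1$ on $I_i$, recalling that the measure is
$CS\,dr$. If $r_i\to0$, the left side is bounded below, while logarithmic
cutoffs make the right side arbitrarily small. If $r_i$ is bounded away from
$0$, a cutoff of unit width gives $m_i=O(1)$. Both cases are impossible.

Schauder estimates now bound all derivatives of $h$, so the set of $s$ for which
\eqref{eq:dir} is solvable is closed. By Proposition~\ref{pr:coer}, the Dirichlet
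problem for $\mathcal P$ is uniquely solvable. Its solution operator preserves
invariant tensors, because $\mathcal P$ commutes with averaging the frame
components over the level sets of $r$. Together with \eqref{eq:C0}, this shows
that the set is open.

Take $s=1$ and let $\varrho\to\infty$. We obtain an invariant solution on
$X_\tau$ which satisfies \eqref{eq:C0} and has bounded derivatives. Regard
\eqref{eq:Phi} as a linear equation for $h$ with right side $2E$. Schauder
estimates then show that all derivatives of $h$ are $O(C^{-2})$. In particular
$W\to0$, so $g_\tau$ is Einstein.
\end{proof}

These metrics are not symmetric, since $\widetilde{\SL}_2(\RR)$ acts faithfully
on $X_\tau$ and is not a linear group.

\section{The topology of the surgered manifolds}\label{sec:top}

\subsection*{An almost flat Cartan connection}
For topological purposes we use a different metric on $M_j$, in which the
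dislocation is spread over the whole tube. By an $\SO_3$-structure we mean an
identification of the tangent spaces with $\fp$, up to the action of $\SO_3$.

\begin{lemm}\label{le:cartan}
For large $j$, the manifold $M_j$ has an $\SO_3$-structure and a compatible
connection $\hn$ with torsion $F\otimes Z$ and curvature $R_0+F\otimes\Xi$. Here
$F$ is a $2$-form supported in the tube. The vector field $Z$ and the skew
endomorphism $\Xi$ are defined on the tube, where $F(Z,\cdot)=0$ and
$\|\Xi\|\le2|Z|$. For all unit vectors $v$,
\[
\|F\||Z|\le\e_0:=0.032,\qquad\|\hn_vF\||Z|+\|F\||\hn_vZ|\le0.24 .
\]
\end{lemm}
\begin{proof}
The Killing field $\mz$ defines an $\omega_0$-parallel section $\mathbf z$ of the
adjoint bundle of $X$. In our frame $\mathbf z=\Ad(e^{-rP_{13}})\mz$, whose $\fp$
and $\fk$ components are $Z=\phi e_\mz$ and $\Xi=-\frac12SK_{13}$. Identify
$X_\tau$ with $X$ as in Lemma~\ref{le:smooth}, and let $\vartheta$ be as in
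\eqref{eq:pot}. Then $\omega_0+\vartheta\,\mathbf z$ is a smooth invariant Cartan
connection on $X_\tau$ with curvature $F\mathbf z$, where $F=d(q\sigma_\mk)$. Its
$\fp$ component is the coframe of $g(q,0)$. Its $\fk$ component $\hn$ is again
given by \eqref{eq:conn0}. The section $\mathbf z$ remains parallel, so
$|\hn_vZ|\le\|\Xi\|=S\le2\phi$.

Take first $q=\tau C^{-1/2}$. Then
\begin{gather*}
F=\frac qb\big(F_0-(1-C^{-1})F_1\big),\\
F_0=-2e^r\wedge e^\mk+e^\ms\wedge(e^1+\sqrt3e^2),\qquad F_1=-e^r\wedge e^\mk+e^\ms\wedge e^1 .
\end{gather*}
Thus $\|F\|=q\sqrt D/(bC)\ge\sqrt3\,q/b$, and
\[
\|F\||Z|=\frac{\tau D}{\sqrt{6C^3(C+1)}}\le\sqrt{3/2}\,\tau<0.0319 .
\]
The radial derivative is $-(T+t)F-(2Tq/bC)F_1$, of norm at most $2.58\|F\|$. A
unit combination of the $K_{ij}$ has norm $2$ on $\fp$, so it multiplies the
operator norm of a $2$-form by at most $4$. The derivative along a unit vector
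in the span of $e_\ms,e_1,e_2$ therefore has norm at most $4\|F\|$. Since $F_0$
is invariant under $K_{12}$ and $(1-C^{-1})/t=T$, the derivative along $e_\mk$
has norm at most $4q/b\le2.31\|F\|$. Altogether $\|\hn_vF\|\le5.3\|F\|$, and the
last quantity in the statement is at most $7.3\cdot0.0319<0.233$.

Now multiply $q$ by $\chi(r/j)$, where $\chi=1$ near $0$ and $\chi=0$ near $1$.
These bounds change by $O(1/j)$, and the structure extends over $M_j$ by the
locally symmetric one.
\end{proof}

\subsection*{Asphericity}
Let $\Upsilon(\xi,\eta,\zeta)=\sqrt{3/8}\,\tr(\xi\eta\zeta)$. This is an
invariant symmetric form on $\fp\otimes\CC$, and
$|\Upsilon(\xi,\eta,\zeta)|\le\sqrt3|\xi||\eta||\zeta|$. It detects the flat
planes.

\begin{lemm}\label{le:cubic}
Let $v_1,v_2\in\fp$ be orthonormal. Put $\varphi=(v_1-iv_2)/\sqrt2$ and
$\psi=\Upsilon(\varphi,\varphi,\varphi)$. The sectional curvature of $R_0$ on
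$v_1\wedge v_2$ is at most $|\psi|^2-1$. Moreover
$|\Upsilon(\varphi,\varphi,\xi)|\le|\xi|$ for all $\xi$, and
$|\psi||\Upsilon(\varphi,\varphi,\xi)|\le\frac12|\xi|$ for $\xi\perp v_1,v_2$.
\end{lemm}
\begin{proof}
The matrix $A=\varphi/\sqrt2$ has $\tr A=\tr A^2=0$, so its adjugate is $A^2$.
Let $s_i$ be the elementary symmetric functions of the eigenvalues of $AA^*$.
Then $s_1=1$, $s_2=\tr(A^2A^{*2})$ and $27s_3=|\psi|^2$. The curvature is
$-2\tr([A,A^*]^2)=12s_2-4$, so the first claim is Schur's inequality
$4s_1s_2\le s_1^3+9s_3$. By Cauchy--Schwarz, the functional
$\Upsilon(\varphi,\varphi,\cdot)$ has norm at most $\sqrt{3s_2}\le1$. It takes
the value $\psi$ on $\varphi$, so its norm on $\varphi^\perp$ is at most
$\sqrt{1-|\psi|^2}$.
\end{proof}

\begin{prop}\label{pr:asph}
For large $j$, the manifold $M_j$ is aspherical.
\end{prop}
\begin{proof}
Use the metric of Lemma~\ref{le:cartan}. By the theorem of Sacks and Uhlenbeck
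\cite{SU}, a closed Riemannian manifold whose universal cover is not
contractible contains a nonconstant conformal branched minimal sphere. Its
tangent planes extend smoothly over the branch points and form an oriented
bundle of degree $d\ge2$. Let $\kappa$ be the curvature, relative to the induced
area form, of the connection which $\hn$ induces on this bundle. We shall show
that $2\pi d=\int\kappa\le0$.

Let $v_1,v_2$ be a local oriented orthonormal frame, define $\varphi$ and $\psi$
as in Lemma~\ref{le:cubic}, and put
\[
\beta=(\hn_\varphi\varphi)^\perp,\qquad\eta=(\hn_{\bar\varphi}\varphi)^\perp .
\]
The difference between $\hn$ and the Levi-Civita connection is
\[
\Theta_vv'=\tfrac12\big(F(v,v')Z-\langle Z,v\rangle F(v',\cdot)-\langle Z,v'\rangle F(v,\cdot)\big),
\]
so $|\Theta_vv'|\le\frac32\e_0|v||v'|$. Let $Z^\top$ be the tangential part of
$Z$. By minimality,
\begin{equation}\label{eq:eta}
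\Theta_{\bar\varphi}\varphi=-\tfrac12\big(F(Z^\top,\cdot)+iF(v_1,v_2)Z\big)=\eta+\eta_0\varphi
\end{equation}
for a scalar $\eta_0$. Hence $|\eta|\le\frac12\|F\||Z|\le\e_0/2$ and
$|\eta_0|\le\e_0/\sqrt2$. The Gauss equation and Lemma~\ref{le:cubic} give
\begin{equation}\label{eq:gauss}
\kappa\le|\psi|^2-1+2\e_0+|\eta|^2-|\beta|^2 .
\end{equation}

Choose a regular value $\delta$ of $|\psi|^2$ slightly less than $1/2$, whose
level set avoids the branch points, and let $\mathcal U=\{|\psi|^2<\delta\}$. We
regard $\psi$ as a section of the cube of the dual line bundle. Where
$\psi\ne0$, the differential of $\Im(\hn\psi/\psi)$ is $3\kappa$ times the area
form. Let $\alpha$ be the $(0,1)$ part of $\bar\psi\hn\psi$; this is a smooth
form on the sphere, and $\Im(\bar\psi\hn\psi)=\frac12*d|\psi|^2+2\Im\alpha$.
Since $\int_{\partial\mathcal U}*d|\psi|^2\ge0$, Stokes' theorem gives
\begin{equation}\label{eq:GB}
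2\pi d=\int_{\mathcal U}\kappa-\frac1{3\delta}\int_{\partial\mathcal U}\Im(\bar\psi\hn\psi)
\le\int_{\mathcal U}\big(\kappa+1.35\,|d\alpha|\big).
\end{equation}

It remains to estimate $d\alpha$ on $\mathcal U$, away from the branch points.
We have $\alpha(\bar\varphi)=3\bar\psi\,\Upsilon(\varphi,\varphi,\eta)$. Choose
the frame so that, at a given point, $\hn\varphi$ has no tangential part. Then
$[\varphi,\bar\varphi]$ is given by the torsion and has norm at most $\e_0$.
Therefore
\begin{multline*}
|d\alpha|\le9|\eta|^2+6|\psi||\Upsilon(\beta,\varphi,\eta)|
+3|\psi||\Upsilon(\varphi,\varphi,\hn_\varphi\eta)|+\e_0|\alpha(\bar\varphi)| .
\end{multline*}
The tangential part of $\hn_\varphi\eta$ has norm at most
$|\eta|(|\beta|+|\eta|)$. By \eqref{eq:eta}, its normal part is
\[
\big((\hn_\varphi\Theta)_{\bar\varphi}\varphi+\Theta_{\bar\eta}\varphi
+\Theta_{\bar\varphi}\beta\big)^\perp-\eta_0\beta .
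\]
Apply the estimate for $\eta$ to the pairs $(\hn_{v_i}F,Z)$ and
$(F,\hn_{v_i}Z)$. This bounds the first term by $0.24/\sqrt2<0.17$, and hence
the whole normal part by $0.17+2.21\e_0|\beta|+0.75\e_0^2$. Using
Lemma~\ref{le:cubic} and $|\psi|^2<1/2$, we find
\[
|d\alpha|\le0.255+8.1\,\e_0|\beta|+4.7\,\e_0^2\le0.26\,(1+|\beta|).
\]
By \eqref{eq:gauss}, the last integrand in \eqref{eq:GB} is at most
\[
-0.435+0.351(1+|\beta|)-|\beta|^2<0 .
\]
Thus $d\le0$, a contradiction.
\end{proof}

\subsection*{The fundamental group}
Matsushima's vanishing argument \cite{Mat} has enough room to absorb the torsion.

\begin{prop}\label{pr:T}
For large $j$, the group $\pi_1(M_j)$ has property {\rm(T)}.
\end{prop}
\begin{proof}
Let $f$ be a smooth section of the flat Hilbert bundle associated to an
orthogonal representation. Put $\alpha=df$ and $\cH_{ik}=\hn_i\alpha_k$. The
torsion is trace-free, since $F(Z,\cdot)=0$. So we may integrate by parts with
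$\hn$, and $\tr\cH=\Delta f$. The skew part of $\cH$ is
$\cH_-=-\frac12\alpha(Z)F$, and $|\cH_-|\le\e_0|\alpha|$. The Ricci identity reads
\[
(\hn_i\hn_j-\hn_j\hn_i)\alpha=R_0(e_i,e_j)\alpha+F_{ij}(\Xi\alpha-\hn_Z\alpha).
\]
Let $\cQ$ be the parallel curvature tensor $R_0+\frac92\mathrm{Id}_{\Lambda^2}$.
Its eigenvalues are $-\frac12$ on $\fk$ and $\frac92$ on the complement, so
$\frac12\cQ_{ijkl}(R_0)_{ijml}=3\delta_{km}$ and
$\|\cQ F\||Z|\le\frac92\sqrt2\,\e_0<0.21$. Integrating by parts,
\[
\int\cQ_{ijkl}\langle\cH_{ik},\cH_{jl}\rangle
\ge3\|\alpha\|_2^2-0.21\|\alpha\|_2\big(2\|\alpha\|_2+\|\cH\|_2\big).
\]
By \eqref{eq:R0}, the integrand on the left is at most
$\frac92|\Delta f|^2-\frac12|\cH|^2+5|\cH_-|^2$. It follows that
$\|\Delta f\|_2^2\ge\frac12\|df\|_2^2$, so the spectrum of $-\Delta$ lies in
$\{0\}\cup[\frac12,\infty)$. If the representation has almost invariant vectors,
a partition of unity shows that $0$ is in the spectrum. It is then an
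eigenvalue, and an eigensection is parallel, that is, an invariant vector.
\end{proof}

\begin{prop}\label{pr:cat}
For large $j$, the group $\pi_1(M_j)$ has no proper cocompact isometric action
on a $\mathrm{CAT}(0)$ space.
\end{prop}
\begin{proof}
By Proposition~\ref{pr:asph}, $\pi_1(M_j)$ is infinite and torsion-free. By
Margulis' normal subgroup theorem \cite{Mar}, every nontrivial normal subgroup of
$\Gamma_j$ has finite index. So the group in \eqref{eq:quot} is finite, and $\mu$
must have infinite order in $\pi_1(M_j)$. In an action as in the statement,
$\mu$ would be a hyperbolic isometry. Translation along its axes would then
define a homomorphism from its centralizer to $\RR$ which is nonzero on $\mu$
\cite[II.6.8, II.6.10]{BH}. Since $\mu$ is central in $\tilde\Lambda$, we would
obtain such a homomorphism on $\tilde\Lambda$.

However, the determinant has discrete image on $\Lambda$, so its kernel is a
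torsion-free uniform lattice in $\SL_2(\RR)$. This is a surface group of some
genus $\gamma\ge2$. Its defining relation lifts to $\tilde\Lambda$ to express
$\mu^{\gamma-1}$ as a product of commutators. Hence every homomorphism
$\tilde\Lambda\to\RR$ vanishes on $\mu$.
\end{proof}

\section{Solving for the Einstein metric on the closed manifolds}\label{sec:glue}

\begin{proof}[Proof of the Main Theorem]
Apply Proposition~\ref{pr:arith} to Lehmer's number, so that $\tau<0.026$. Let
$\chi_j(r)$ be translates of a fixed cutoff function with values in $[0,1]$,
equal to $1$ for $r\le j-2$ and to $0$ for $r\ge j-1$. Take $q,n$ from
\S\ref{sec:app} and $h$ from Theorem~\ref{th:model}, and define on $M_j$
\[
\bar g_j=g(\chi_jq,\chi_jn),\qquad h_j=\chi_jh,
\]
extended by $g_0$ and by $0$ outside the tube. The metrics $\bar g_j$ have
uniformly bounded geometry, because $Y_\tau$ is fixed and all the
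$\Gamma_j\backslash X$ cover $\Gamma\backslash X$.

The tensor $\Phi_1(h_j)$, formed with background $\bar g_j$, is supported in
$\{j-2\le r\le j-1\}$. It is $O(e^{-4j})$ there, with all derivatives, and this
region has volume $O(e^{4j})$. Thus $\Phi_1(h_j)\to0$ in
$\mathcal C^{0,\alpha}\cap L^2$. For large $j$ the pair $(\bar g_j,h_j)$ is
admissible, by Proposition~\ref{pr:app}. By Proposition~\ref{pr:coer} and local
elliptic estimates, the linearization at $h_j$ of
\[
\Phi_1:\mathcal C^{2,\alpha}\cap W^{2,2}\longrightarrow\mathcal C^{0,\alpha}\cap L^2
\]
is invertible, with inverse bounded independently of $j$; each intersection is
given the sum of the two norms. The derivative of this map is uniformly Lipschitz
on a ball of fixed radius about $h_j$. The contraction mapping theorem therefore
gives, for large $j$, a solution of $\Phi_1(h_j+k_j)=0$ with $k_j\to0$ in
$\mathcal C^{2,\alpha}$. Since $M_j$ is closed, $g_j=\bar g_j+h_j+k_j$ is a
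smooth Einstein metric.

Assertion (3) follows from this description and the decay of $g_\tau-g_0$.
Assertions (1) and (2) are Propositions \ref{pr:asph}, \ref{pr:T} and
\ref{pr:cat}; recall that an aspherical locally symmetric manifold has
nonpositive curvature. Finally, $\dim H^1(M_j;\FF_2)\ge j-1$ by \eqref{eq:quot}
and Proposition~\ref{pr:arith}. After passing to a subsequence, the fundamental
groups are therefore distinct.
\end{proof}

Pinching theorems for symmetric spaces of noncompact type, with constants
depending on the diameter, go back to Min-Oo and Ruh \cite{MR}. For real
hyperbolic space of dimension at least four this dependence cannot be removed
\cite{GT}. For $X$, removing it would settle an open problem in number theory.

\begin{coro}\label{cor:salem}
Suppose there is a $\delta>0$ such that every closed Riemannian five-manifold
whose curvature tensor is within $\delta$ of $R_0$ at each point, in some
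orthonormal frame, is homotopy equivalent to a closed locally symmetric manifold.
Then the Salem numbers are bounded away from $1$.
\end{coro}
\begin{proof}
Carry out the construction with a Salem number $u_*$ close to $1$. By
Proposition~\ref{pr:app}, the curvature of $\bar g_j$ is within
$12\tau\le2\log u_*$ of $R_0$ for large $j$. By Propositions \ref{pr:asph} and
\ref{pr:cat}, we must have $2\log u_*\ge\delta$.
\end{proof}

\appendix
\section{Elementary inequalities}
We prove Lemma~\ref{le:elem}. By homogeneity we may take $\tau=1$. The bound for
$u_1$ follows from $D=3S^2+4\ge4\sqrt3S$. Put $x=t^2\in[0,1)$, so that
$C=(1+x)/(1-x)$. From \eqref{eq:sol},
\[
w^2=\frac{4(7+8x)^2(1-x)}{1+x}\le200,\qquad
0\le Dq=\frac{2(1-x^3)(2+3x)}{(1+2x)\sqrt C}\le4 .
\]
The first inequality is equivalent to $1-13x+48x^2+64x^3\ge0$, which holds
because $13^2<4\cdot48$. Hence $(w-Dq)^2\le330$. Now
\[
u_2=\frac{w-Dq}{bC\sqrt{3D}},\qquad
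\nu=\frac{2(C-1)w}{b\sqrt D\,(3C-1)(C+1)},\qquad w_2=\frac{Dq}{2\sqrt3\,bC} .
\]
We have $(3C+1)(3C-1)^2(C+1)^2\ge8C^2\cdot2C\cdot4C=64C^4$, and
$D(C+1)=8C^2+(C-1)^2(3C+1)$. Therefore
\[
C^4(u_2^2+\nu^2)\le\frac{220\,C^2+25(C-1)^2(3C+1)}{D(C+1)}\le27.5 .
\]
Next,
\[
C^4w_2^2=\frac{(1-x^3)^2(2+3x)^2(1+x)}{3(1+2x)^2}\le\frac{4+5x^2}{3(1+2x^3)}\le1.5 .
\]

For $\upsilon$ we find
\[
C^4|\upsilon|=\frac{tx(1-x)}{2\sqrt3}\cdot\frac{(7+8x)(2+3x)(1+x)^3(1-x^3)}{(1+2x)^3}.
\]
The second factor is at most $15$. Indeed, $15$ times its denominator minus its
numerator is
\[
1+11x+3x^2-63x^3-30x^4+153x^5+197x^6+109x^7+24x^8,
\]
and $11x+153x^5\ge63x^3$, $3x^2+197x^6\ge30x^4$. Thus
$C^4|\upsilon|\le4.34\,tx(1-x)$. Since $x(1-x)\le1/4$ and $x^{3/2}(1-x)\le0.186$,
this gives both bounds for $\upsilon$.

Finally, $SD\upsilon$ is a constant multiple of
\[
x^2(1-x)^3m(x),\qquad m(x)=\frac{7+8x}{1+x}\cdot\frac{2+3x}{1+2x}\cdot\Big(\frac{1+x+x^2}{1+2x}\Big)^2 .
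\]
The three factors contribute at most $1/15$, $1/7$ and $2/3$ to $|xm'/m|$, which
is therefore less than $1$. Since $dx/dr=2t(1-x)$,
\[
C^4|\upsilon^\sharp|\le8.68\,x(1-x)\big(|2-5x|+1-x\big)\le8.68\cdot0.38<4 .
\]

\end{document}
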